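\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mf}[1]{\mathbf{#1}}
\newcommand{\pa}{\partial}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title[Dimension-free Liouville theorems]{Dimension-free Liouville theorems for the subquadratic profiles of an elliptic system modelling phase separation}
\author{Claude}
\date{Autonomous unpublished manuscript}

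\begin{document}

\begin{abstract}
Positive entire solutions with algebraic growth of
\[
-\Delta u_i=-\sum_{j\neq i}u_iu_j^2\quad\text{in }\R^N,\qquad i=1,\dots,k,
\]
are asymptotic to homogeneous segregated configurations. Soave and Terracini proved that the two lowest degrees of such configurations are $1$ and $3/2$. We study all the degrees below $2$, with estimates which involve neither $N$ nor $k$. Our main result is that a homogeneous segregated configuration of degree less than $2$ depends on at most $14$ variables. At degree $2$ no bound of this kind holds. We also prove that no degree lies in $(3/2,\sqrt3\,]$, and that entire segregated configurations with subquadratic growth depend on a number of variables controlled by the growth alone. The results apply to harmonic maps into trees and to spectral optimal partitions. They are derived from two eigenvalue inequalities, valid for every flat line bundle over every open subset of the sphere.
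\end{abstract}

\maketitle

\section{Introduction}

We are interested in the behaviour at infinity of the positive solutions $\mf u=(u_1,\dots,u_k)$ of
\begin{equation}\label{system}
-\Delta u_i=-\sum_{j\neq i}u_j^2u_i\qquad\text{in }\R^N,\quad i=1,\dots,k,
\end{equation}
where $N,k\ge2$. Let $H(r):=r^{1-N}\int_{\pa B_r}\sum_iu_i^2$. The \emph{growth rate} of $\mf u$ is the limit $d$ of $\log H(r)/(2\log r)$ as $r\to+\infty$. A \emph{blow-down limit} is a locally uniform limit of $\mf u(R\,\cdot)/\sqrt{H(R)}$ along a sequence $R\to+\infty$. Our main result says that, below quadratic growth, no new asymptotic profile appears in high dimension.

\begin{theorem}\label{thm:main}
Let $\mf u$ be a positive solution of \eqref{system} with growth rate $d<2$. Then every blow-down limit of $\mf u$ is, after a rotation, a function of at most $14$ variables.
\end{theorem}

In the lower part of the subquadratic range we obtain a Liouville-type theorem.

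\begin{theorem}\label{thm:liouville}
Let $\mf u$ be a positive solution of \eqref{system} such that, for some $C>0$,
\[
u_1(x)+\dots+u_k(x)\le C\big(1+|x|^{\sqrt3}\big)\qquad\text{in }\R^N.
\]
Then either $k=2$ and $d=1$, or $k=3$ and $d=3/2$.
\end{theorem}

Let us first recall what is known. System \eqref{system} describes the interfaces between strongly repelling Bose--Einstein condensates. Positive solutions grow at least linearly \cite{NTTV}. For $k=2$ the blow-down limits are given by harmonic polynomials \cite{BTWW}, and linear growth forces $1$-dimensional symmetry \cite{Wa}. For general $k$ the profiles need not come from a single-valued harmonic function, and the basic result is the following. The class $\cG(\R^N)$ is recalled in Definition \ref{def:G}.

\begin{thmx}[Theorem 1.4, Proposition 1.5 and Corollary 1.9 in \cite{ST}]\label{thm:ST}
Let $\mf u$ be a positive solution of \eqref{system} with algebraic growth. Its growth rate $d$ exists. Blow-down limits exist, belong to $\cG(\R^N)$, and are homogeneous of degree $d$. Either $d=1$ and $k=2$, or $d=3/2$ and $k=3$, or $d>3/2$.
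\end{thmx}

The same homogeneous configurations are the tangent maps of harmonic maps into trees and of optimal partitions for Dirichlet eigenvalues \cite{GS,CL,TT}. Which degrees occur is a basic question of that theory; see the survey \cite{OV2}. Ognibene and Velichkov \cite{OV1} described the free boundary near points of frequency $3/2$. Their epiperimetric inequality also separates $3/2$ from the higher frequencies, by an unspecified amount which depends on $N$.

Above $3/2$ the picture is no longer planar. The four faces of a regular spherical tetrahedron, each carrying its first Dirichlet eigenfunction, give a configuration in $\R^3$ of degree
\[
d_T=1.8257\ldots
\]
See \cite{HHT,TW} for this example, \cite{DS} for the numerical value, \cite{SZ} for entire solutions with tetrahedral symmetry, and \cite{Tj} for the regularity of the corresponding junctions. Thus the convexity argument of \cite{ACS}, which shows in the thin obstacle problem that $3/2$ is the only degree in $(1,2)$, can have no analogue here. To our knowledge, no bound independent of $N$ was available either for the gap above $3/2$ or for the number of variables of a subquadratic profile.

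\subsection{Notation and further results}

\begin{itemize}
\item A \emph{cone of degree $d$} is an element of $\cG(\R^N)$ which is homogeneous of degree $d>0$ with respect to the origin.
\item For $\mf v\in\cG(\R^N)$ we put $|\mf v|:=v_1+\dots+v_k$. The \emph{number of variables} $n(\mf v)$ is the codimension of the space of vectors $\theta$ such that $\mf v(\cdot+t\theta)=\mf v$ for all $t\in\R$.
\item Integrals over $\Sp^{n-1}$ are taken with respect to the uniform probability measure.
\item For matrices, $A:B=\sum_{ij}A_{ij}B_{ij}$ and $|A|^2=A:A$.
\end{itemize}

Theorems \ref{thm:main} and \ref{thm:liouville} are consequences of the next statement.

\begin{theorem}\label{thm:cones}
Let $\mf v$ be a cone of degree $d<2$ in $\R^N$, with any number of components, and let $n=n(\mf v)$. Then:
\begin{itemize}
\item[($i$)] $n\le14$;
\item[($ii$)] if $n\ge3$, then $n<2+\dfrac{(d-1)^2}{2-d}$;
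\item[($iii$)] if $d\le\sqrt3$, then, up to a rotation and a positive factor, either $|\mf v|=|x_1|$ or $|\mf v|=|\re(x_1+ix_2)^{3/2}|$.
\end{itemize}
\end{theorem}

The threshold $2$ is optimal: if $Q$ is a nondegenerate harmonic quadratic form on $\R^N$, then $(Q^+,Q^-)$ is a cone of degree $2$ which depends on all $N$ variables. By ($i$), the classification of the subquadratic cones in all dimensions is a problem in $\R^{14}$. By ($ii$), the cones of degree at most $d_T$ depend on at most five variables.

Blow-up limits of harmonic maps into trees and of spectral optimal partitions are cones \cite{CL,TT}, and their degree is the Almgren frequency of the point. We therefore have the following.

\begin{corollary}\label{cor:frequency}
For these problems, in every dimension, the frequency of a free boundary point is $1$, or $3/2$, or larger than $\sqrt3$. At a point of frequency less than $2$, every blow-up limit depends on at most $14$ variables.
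\end{corollary}

We can also drop homogeneity, at the price of a bound which depends on the growth.

\begin{theorem}\label{thm:entire}
Let $\mf v\in\cG(\R^N)$ satisfy $|\mf v(x)|\le C(1+|x|)^d$ for some $1\le d<2$. Then $n=n(\mf v)$ satisfies
\[
(2-d)\,n\le1+2\log n.
\]
In particular $n(\mf v)$ is bounded in terms of $d$ only.
\end{theorem}

The proofs are spectral. Away from its singular set, a cone is the modulus of a harmonic section $U$ of a flat real line bundle. If the cone depends on $n$ variables, the derivatives of $U$ give $n$ independent eigensections on $\Sp^{n-1}$, with a common eigenvalue which is less than $n-1$ when $d<2$. Since almost nothing is known about the singular set, we need inequalities which hold for \emph{all} bundles. The eigenvalues $\lambda_1\le\lambda_2\le\cdots$ below are defined in Subsection \ref{sub:bundles}.

\begin{theorem}\label{thm:spectral}
Let $n\ge2$, let $\Omega\subset\Sp^{n-1}$ be open and nonempty, and let $\cI$ be a flat real line bundle over $\Omega$ with holonomy in $\{\pm1\}$.
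\begin{itemize}
\item[($i$)] For every $m\ge1$ we have $\lambda_m\ge n(1-2/m)$.
\item[($ii$)] If $n\ge15$ and $\lambda\le n-1$ is an eigenvalue of multiplicity $m$, then
\[
m\Big(1+\frac{n-7}{3(n-1)}\,(n-1-\lambda)\Big)\le n.
\]
\end{itemize}
\end{theorem}

Equality holds in ($ii$) for the linear functions on the whole sphere. It is this sharpness that gives a bound in Theorem \ref{thm:main} which does not deteriorate as $d\to2$.

The idea is to work with the matrix of the products of the eigensections. This matrix is single-valued, so it can be expanded in ordinary spherical harmonics. The eigenvalue equation then becomes a family of linear inequalities on the norms of its harmonic components, which we combine as in Delsarte's linear programming method \cite{DGS}.

Several ingredients have precedents. Multiplicity bounds through $\sum_i\phi_i^2$ go back to Li \cite{Li}, the rank inequality in Lemma \ref{lem:antipodal} is the one behind Welch's bound \cite{We}, and the radial comparison in Lemma \ref{lem:constraints} is in the spirit of Chiti \cite{Ch}. Counting slowly growing solutions in order to bound a dimension is a theme of Colding and Minicozzi \cite{CM}. Eigensections of flat line bundles over the sphere are studied in \cite{HHT,TW,CH}.

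\begin{remark}\label{rem:limits}
We do not obtain a complete classification. We expect that $14$ can be replaced by $3$, and that Theorem \ref{thm:liouville} holds with any exponent less than $d_T$; we prove neither statement. Moreover, Theorem \ref{thm:main} concerns the blow-down limits. We make no claim on the symmetry of the solution $\mf u$ itself.
\end{remark}

\subsection*{Structure of the paper}
Section \ref{sec:prel} contains the background on segregated configurations, flat bundles and spherical harmonics. Theorem \ref{thm:spectral} is proved in Section \ref{sec:spectral}. In Section \ref{sec:liouville} we deduce Theorems \ref{thm:cones}, \ref{thm:main} and \ref{thm:liouville}, and in Section \ref{sec:symmetry} we prove Theorem \ref{thm:entire}.

\section{Preliminaries}\label{sec:prel}

\subsection{Segregated configurations}

The following class was introduced in \cite{TT}.

\begin{definition}\label{def:G}
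$\cG(\R^N)$ is the set of the maps $\mf v=(v_1,\dots,v_k)\not\equiv\mf0$, with nonnegative and locally Lipschitz components, such that:
\begin{itemize}
\item $v_iv_j\equiv0$ for $i\neq j$;
\item $\Delta v_i$ is a nonnegative Radon measure supported on $\pa\{v_i>0\}$;
\item for every $x_0$, the function $E(r)=r^{2-N}\int_{B_r(x_0)}|\nabla\mf v|^2$ is absolutely continuous, with $E'(r)=2r^{2-N}\int_{\pa B_r(x_0)}\sum_i(\pa_\nu v_i)^2$.
\end{itemize}
\end{definition}

The Almgren quotient $E(r)/\big(r^{1-N}\int_{\pa B_r(x_0)}\sum_iv_i^2\big)$ is nondecreasing in $r$. Its limit as $r\to0$ is the \emph{frequency} of $x_0$. We use the following results of Tavares and Terracini.

\begin{proposition}[\cite{TT}]\label{prop:TT}
Let $\mf v\in\cG(\R^N)$, and let $\Sigma$ be the set of the zeros of $\mf v$ with frequency larger than $1$.
\begin{itemize}
\item[($i$)] $\Sigma$ is closed, has Hausdorff dimension at most $N-2$, and is locally finite if $N=2$. On $\Sigma$ the frequency is at least $1+\delta_N$, where $\delta_N>0$.
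\item[($ii$)] Near each point outside $\Sigma$ we have $|\mf v|=|h|$ for a harmonic function $h\not\equiv0$.
\item[($iii$)] $|\nabla\mf v(x)|\to0$ as $x$ tends to a point of $\Sigma$.
\item[($iv$)] Every normalized blow-up sequence at a zero of $\mf v$ has a subsequence which converges, locally uniformly and in $H^1_{\rm loc}$, to a cone.
\end{itemize}
\end{proposition}

Two of the functions $h$ in ($ii$) agree up to a locally constant sign where both are defined. These signs define a flat real line bundle $\cI$ over $\R^N\setminus\Sigma$, and the functions $h$ define a harmonic section $U$ of $\cI$ with $|U|=|\mf v|$. For $\theta\in\R^N$, the derivative $\pa_\theta U$ is again a harmonic section. It vanishes identically if and only if $\mf v$ is invariant in the direction $\theta$. Hence
\begin{equation}\label{dimension}
\dim\{\pa_\theta U:\theta\in\R^N\}=n(\mf v).
\end{equation}
The restriction of $\mf v$ to the orthogonal complement of its invariant directions belongs to $\cG(\R^{n(\mf v)})$.

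\begin{lemma}\label{lem:finite}
If $\mf v$ is a cone in $\R^3$, then $\Sigma\cap\Sp^2$ is finite.
\end{lemma}

\begin{proof}
Suppose that distinct points $x_j\in\Sigma\cap\Sp^2$ converge to $x_0$, and blow up at $x_0$ with radii $|x_j-x_0|$. Since $\mf v$ is homogeneous, the limiting cone is invariant in the direction $x_0$ (see the proof of Lemma 4.2 in \cite{ST}). By Proposition \ref{prop:TT}($i$) in the plane, its singular set is contained in the axis $\R x_0$. Up to a subsequence, $(x_j-x_0)/|x_j-x_0|$ tends to a unit vector $y\perp x_0$. By the monotonicity of the Almgren quotient and the convergence, $y$ is a zero of the limiting cone with frequency at least $1+\delta_3$. This is a contradiction.
\end{proof}

\subsection{Flat line bundles}\label{sub:bundles}

Let $\Omega$ and $\cI$ be as in Theorem \ref{thm:spectral}, and let $H^1_0(\Omega;\cI)$ be the closure in the $H^1$ norm of the smooth sections with compact support. The product of two sections is a function, which we extend by zero outside $\Omega$.

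If $\phi\in H_0^1(\Omega;\cI)$, then $|\phi|\in H^1(\Sp^{n-1})$ and $|\nabla|\phi||\le|\nabla\phi|$. Therefore the Sobolev inequality holds for sections, and together with the local Rellich theorem it shows that $H^1_0(\Omega;\cI)$ embeds compactly in $L^2$. The form $\int|\nabla\phi|^2$ thus has discrete spectrum $\lambda_1\le\lambda_2\le\cdots$. The eigensections are bounded, by Moser's iteration.

Let $\phi_1,\dots,\phi_m$ be orthonormal eigensections with eigenvalues $\mu_1,\dots,\mu_m$. We define two matrix-valued functions on $\Sp^{n-1}$:
\[
F_{ij}:=\phi_i\phi_j\in H^1\cap L^\infty,\qquad \Gamma_{ij}:=\nabla\phi_i\cdot\nabla\phi_j\in L^1.
\]
Both $F$ and $\Gamma$ are positive semidefinite, $F$ has rank at most one, and $\int F=I_m$. If $\eta\in H^1\cap L^\infty(\Sp^{n-1})$, then $\eta\phi_j\in H_0^1(\Omega;\cI)$. Testing the equation of $\phi_i$ with $\eta\phi_j$, and that of $\phi_j$ with $\eta\phi_i$, we obtain
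\begin{equation}\label{weak}
\int\nabla F_{ij}\cdot\nabla\eta+2\int\Gamma_{ij}\,\eta=(\mu_i+\mu_j)\int F_{ij}\,\eta .
\end{equation}
This identity holds on the whole sphere, and it is the only place where the bundle enters.

The next lemma links this setting with segregated configurations.

\begin{lemma}\label{lem:derivatives}
Let $\mf v\in\cG(\R^N)$ and $\phi=\pa_\theta U$. For every $\zeta\in C_c^\infty(\R^N)$ we have $\zeta\phi\in H^1_0(\R^N\setminus\Sigma;\cI)$ and
\begin{equation}\label{caccioppoli}
\int\zeta^2|\nabla\phi|^2\le4\int\phi^2|\nabla\zeta|^2 .
\end{equation}
If $\mf v$ is a cone of degree $d$ and $\phi\not\equiv0$, then $\phi$ restricts to an eigensection on $\Sp^{N-1}\setminus\Sigma$ with eigenvalue $(d-1)(d+N-3)$.
\end{lemma}

\begin{proof}
Let $\phi_\varepsilon:=(1-\varepsilon/|\phi|)^+\phi$. By Proposition \ref{prop:TT}($iii$), $\zeta^2\phi_\varepsilon$ is a Lipschitz section with compact support in $\R^N\setminus\Sigma$. Using it as a test section for $\Delta\phi=0$, we find
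\[
\int\zeta^2|\nabla\phi_\varepsilon|^2=-2\int\zeta\phi_\varepsilon\nabla\phi_\varepsilon\cdot\nabla\zeta .
\]
This gives \eqref{caccioppoli} for $\phi_\varepsilon$, and we let $\varepsilon\to0$. If $\mf v$ is a cone, then $\phi$ is homogeneous of degree $d-1$, so it solves the eigenvalue equation on $\Sp^{N-1}\setminus\Sigma$. The same truncation shows that it belongs to $H_0^1$.
\end{proof}

\subsection{Spherical harmonics}

Let $n\ge3$. The eigenvalues of $-\Delta_{\Sp^{n-1}}$ are $\Lambda_l=l(l+n-2)$. We denote by $P_l$ the corresponding projections, and by $\chi_l=\chi_l^{(n)}$ the Gegenbauer polynomials normalized by $\chi_l(1)=1$. In particular
\[
\chi_0=1,\qquad\chi_1=s,\qquad\chi_2=\frac{ns^2-1}{n-1},\qquad\chi_3=\frac{(n+2)s^3-3s}{n-1}.
\]
Let $M_sf(x)$ be the average of $f$ over $\{y\in\Sp^{n-1}:x\cdot y=s\}$, with $M_1f=f$. We recall three classical formulae \cite[Chapter 2]{AH}:
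\begin{equation}\label{gegenbauer}
\begin{gathered}
M_s=\sum_l\chi_l(s)P_l,\qquad \chi_l'=\frac{\Lambda_l}{n-1}\,\chi^{(n+2)}_{l-1},\\
\chi_l(s)=\int_{\Sp^{n-2}}\big(s+i\sqrt{1-s^2}\,\xi_1\big)^l\,d\xi .
\end{gathered}
\end{equation}
They imply $|\chi_l|\le1$ and $|\chi_l'|\le\Lambda_l/(n-1)$ on $[-1,1]$.

\begin{lemma}\label{lem:tail}
If $n\ge15$ and $l\ge4$, then $|\chi_l(-\frac12)|\le\frac1{10}$ and $|\chi_l'(-\frac12)|\le\frac{\Lambda_l}{5(n-1)}$.
\end{lemma}

\begin{proof}
At $s=-1/2$ the integrand in \eqref{gegenbauer} has modulus $w^{l/2}$, where $w=\frac14+\frac34\xi_1^2\le1$. Moreover
\[
\int_{\Sp^{n-2}}w^2=\frac1{16}+\frac{3}{8(n-1)}+\frac{27}{16(n^2-1)}<\frac1{10}\qquad\text{for }n\ge15 .
\]
This proves the first bound. By H\"older's inequality,
\[
|\chi_{l-1}^{(n+2)}(-\tfrac12)|\le\int_{\Sp^{n}}w^{3/2}\le10^{-3/4}<\tfrac15,
\]
which gives the second one.
\end{proof}

\section{Eigenvalue inequalities for flat line bundles}\label{sec:spectral}

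\subsection{The antipodal estimate}

Point ($i$) of Theorem \ref{thm:spectral} is contained in the following lemma.

\begin{lemma}\label{lem:antipodal}
Let $\phi_1,\dots,\phi_m$ be orthonormal eigensections with eigenvalues at most $\lambda$. Then $(n-\lambda)m\le2n$. The inequality is strict unless $\sum_i\phi_i^2$ is constant almost everywhere on $\Sp^{n-1}$.
\end{lemma}

\begin{proof}
We may assume $\lambda<n$. Let $F^e(x):=\frac12\big(F(x)+F(-x)\big)$. We take $\eta=F^e_{ij}$ in \eqref{weak} and sum over $i,j$. Since $F^e$ and $\Gamma$ are positive semidefinite, $F^e:\Gamma\ge0$. Since even and odd functions are orthogonal in $L^2$ and in $H^1$, we obtain
\[
\int|\nabla F^e|^2\le2\lambda\int|F^e|^2 .
\]
The first nonzero eigenvalue of $-\Delta_{\Sp^{n-1}}$ on even functions is $2n$, and $\int F^e=I_m$. Hence the left-hand side is at least $2n\big(\int|F^e|^2-m\big)$, and
\begin{equation}\label{even}
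(n-\lambda)\int|F^e|^2\le nm .
\end{equation}
Now put $\rho^2:=\tr F=\sum_i\phi_i^2$. As $F$ has rank at most one, $|F|=\rho^2$, and
\[
|F^e(x)|^2\ge\frac{\rho^4(x)+\rho^4(-x)}4 .
\]
Thus $\int|F^e|^2\ge\frac12\int\rho^4\ge\frac12m^2$, and the last inequality is strict unless $\rho$ is constant. We conclude by \eqref{even}.
\end{proof}

\subsection{The sharp multiplicity estimate}

For the linear functions we have $m=n$ and $\lambda=n-1$, so Lemma \ref{lem:antipodal} loses a factor $2$. The loss comes from the odd part of $F$, on which we have no information so far. We recover it by comparing points at distance $2\pi/3$.

Let $n\ge3$, and let $\phi_1,\dots,\phi_m$ be orthonormal eigensections with the same eigenvalue $\lambda$. Put $f_l:=\int|P_lF|^2\ge0$. Since $F\in H^1$, we have $\sum_l\Lambda_lf_l<\infty$. Hence the series
\[
g(s):=\sum_lf_l\chi_l(s),\qquad h(s):=\sum_l(2\lambda-\Lambda_l)f_l\chi_l(s),
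\]
and the series of the derivatives for $g'$, converge absolutely and uniformly on $[-1,1]$. Note that
\begin{equation}\label{endpoints}
f_0=m,\qquad g(1)=\int\rho^4\ge m^2 .
\end{equation}

\begin{lemma}\label{lem:constraints}
We have $g\ge0$ and $h\ge0$ on $[-1,1]$. Moreover
\[
h(-\tfrac12)+3g'(-\tfrac12)+6g(-\tfrac12)\ge0 .
\]
\end{lemma}

\begin{proof}
Let $(x,\xi)$ be uniformly distributed among the pairs of orthonormal vectors of $\R^n$, and let $\E$ denote the corresponding average. Put $y=sx+\sqrt{1-s^2}\,\xi$. For fixed $s$, both $x$ and $y$ are uniformly distributed on $\Sp^{n-1}$. Let
\[
K(x,y):=\sum_i\phi_i(x)\phi_i(y),
\]
extended by zero outside $\Omega\times\Omega$. This kernel is defined up to a sign, and
\[
K^2=F(x):F(y),\qquad|\nabla_yK|^2=F(x):\Gamma(y).
\]
By \eqref{gegenbauer}, $g(s)=\int F:M_sF=\E[K^2]\ge0$. The choice $\eta=M_sF_{ij}$ is admissible in \eqref{weak}. Summing over $i,j$ gives
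\[
h(s)=2\int M_sF:\Gamma=2\,\E\big[|\nabla_yK|^2\big]\ge0 .
\]

Now let $|s|<1$. The vector $\pa_sy$ is tangent to the sphere at $y$ and has length $(1-s^2)^{-1/2}$. Writing $K_s:=\nabla_yK\cdot\pa_sy$, we have
\begin{equation}\label{radial}
h(s)\ge2(1-s^2)\,\E[K_s^2].
\end{equation}
We also have
\begin{equation}\label{gprime}
g'(s)=\E\big[F(x):(\nabla F(y)\cdot\pa_sy)\big]=2\,\E[KK_s].
\end{equation}
Indeed, the first equality in \eqref{gprime} holds if $F$ is replaced by a finite sum of spherical harmonics, and both of its sides are continuous with respect to the $H^1$ norm of $F$.

Finally we take $s=-1/2$ and use $K_s^2\ge-4KK_s-4K^2$. By \eqref{radial} and \eqref{gprime},
\[
h(-\tfrac12)\ge\tfrac32\big(-2g'(-\tfrac12)-4g(-\tfrac12)\big).\qedhere
\]
\end{proof}

The last elementary inequality was chosen so as to be an equality for the kernel $K=n\,x\cdot y$ of the linear functions.

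\begin{proof}[Proof of Theorem \ref{thm:spectral}($ii$)]
Let $n\ge15$, and put
\[
\varepsilon:=n-1-\lambda\ge0,\qquad\beta:=\frac{n-7}{6(n-1)}\ge\frac2{21}.
\]

\emph{Step 1) A linear inequality for the numbers $f_l$.} Define
\[
b_l:=2(n-1)-\Lambda_l,\qquad a_l:=(b_l+6)\chi_l(-\tfrac12)+3\chi_l'(-\tfrac12).
\]
By Lemma \ref{lem:constraints},
\begin{align*}
\sum_la_lf_l&=\big(h+3g'+6g\big)(-\tfrac12)+2\varepsilon g(-\tfrac12)\ge0,\\
\sum_lb_lf_l&=h(1)+2\varepsilon g(1)\ge2\varepsilon g(1).
\end{align*}
Since $\sum_lf_l=g(1)$, it follows that
\begin{equation}\label{combination}
(1+2\beta\varepsilon)\,g(1)\le\sum_lc_lf_l,\qquad\text{where }c_l:=\frac{a_l}3+\beta b_l+1 .
\end{equation}

\emph{Step 2) $c_0=n$, and $c_l\le0$ for every $l\ge1$.} The explicit expressions of $\chi_0,\dots,\chi_3$ give the following values.
\[
\renewcommand{\arraystretch}{2.1}
\begin{array}{c|c|c|c}
l&b_l&a_l&c_l\\ \hline
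0&2(n-1)&2n+4&n\\
1&n-1&-\dfrac{n-1}2&0\\
2&-2&-\dfrac{2n+4}{n-1}&0\\
3&-(n+5)&\dfrac{n^2+7n-26}{8(n-1)}&-\dfrac{(n-15)(n+2)}{8(n-1)}
\end{array}
\]
In particular $c_3\le0$, because $n\ge15$.

For $l\ge4$ let $D:=-b_l$. Then $D\ge2n+10\ge40$ and $\Lambda_l=D+2(n-1)$. By Lemma \ref{lem:tail},
\[
\frac{a_l}3\le\frac{D-6}{30}+\frac15\Big(\frac D{n-1}+2\Big)\le\frac D{30}+\frac D{70}+\frac15=\frac D{21}+\frac15 .
\]
As $\beta\ge2/21$, we obtain $c_l\le\frac65-\frac D{21}<0$.

\emph{Step 3) Conclusion.} By \eqref{endpoints}, \eqref{combination} and Step 2,
\[
(1+2\beta\varepsilon)\,m^2\le(1+2\beta\varepsilon)\,g(1)\le nf_0=nm,
\]
which is the desired inequality.
\end{proof}

\section{Liouville-type theorems}\label{sec:liouville}

In the first two subsections $\mf v$ is a cone of degree $d<2$. After a restriction, we may and do assume that it is defined on $\R^n$, where $n=n(\mf v)$. Since $\mf v$ is locally Lipschitz, $d\ge1$.

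\subsection{Cones in three or more variables}

\begin{proof}[Proof of Theorem \ref{thm:cones}($i$) and ($ii$)]
We may assume $n\ge3$. We first observe that $\cI$ is a nontrivial bundle over $\Sp^{n-1}\setminus\Sigma$. Otherwise $U$ would be a single-valued function on the sphere. It would be Lipschitz, and would solve the eigenvalue equation outside a closed set of dimension at most $n-3$. Such a set has zero $(n-2)$-dimensional measure, hence is removable for Lipschitz solutions. So $U$ would be a spherical harmonic of degree $d<2$, and $n$ would be $1$. Since $\Sp^{n-1}$ is simply connected, it follows that $\Sigma\cap\Sp^{n-1}\neq\emptyset$.

By \eqref{dimension} and Lemma \ref{lem:derivatives}, the sections $\pa_\theta U$ form an $n$-dimensional space of eigensections with eigenvalue
\[
\lambda=(d-1)(d+n-3)<n-1 .
\]
If $n\ge15$, Theorem \ref{thm:spectral}($ii$) shows that the multiplicity of $\lambda$ is less than $n$. Hence $n\le14$, which is ($i$).

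Let $\phi_1,\dots,\phi_n$ be an orthonormal basis of the same space. By Proposition \ref{prop:TT}($iii$), the function $\sum_i\phi_i^2$ is continuous on $\Sp^{n-1}$ and vanishes on $\Sigma$, so it is not constant. Lemma \ref{lem:antipodal} with $m=n$ gives $\lambda>n-2$, that is,
\[
(d-1)^2>(n-2)(2-d).
\]
This is ($ii$).
\end{proof}

For $n\ge4$ the last inequality gives $(d-1)^2>2(2-d)$, or equivalently
\begin{equation}\label{sqrt3}
d>\sqrt3 .
\end{equation}
For $n=3$ it is too weak, and we use the topology of the nodal set instead.

\subsection{Cones in exactly three variables}

We use the Faber--Krahn inequality on $\Sp^2$: among the open sets of given area, the caps minimize the first Dirichlet eigenvalue \cite{Spe,FH}. A hemisphere has first eigenvalue $2$.

\begin{lemma}\label{lem:cap}
A cap of $\Sp^2$ with area $\pi$ has first eigenvalue larger than $\Lambda:=\frac74\cdot\frac{11}4$.
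\end{lemma}

\begin{proof}
Let $t$ be the distance from the centre and $y=\sin^2(t/2)$, so that the closed cap is $\{y\le1/4\}$. The regular radial solution of $-\Delta w=\Lambda w$ is $w=\sum_j\alpha_jy^j$, where $\alpha_0=1$ and
\[
\alpha_{j+1}=\frac{j(j+1)-\Lambda}{(j+1)^2}\,\alpha_j .
\]
Since $2<\Lambda<6$, we have $\alpha_j>0$ for $j\ge2$. Therefore
\[
w\ge1-\Lambda y+\tfrac14\Lambda(\Lambda-2)y^2 .
\]
The right-hand side decreases on $[0,1/4]$ and equals $137/16384$ at $y=1/4$. So $w$ is positive on the closed cap, which proves the claim.
\end{proof}

\begin{proposition}\label{prop:three}
If $n=3$ and $d<2$, then $d>7/4$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:finite}, $\Sigma\cap\Sp^2$ is finite. We call \emph{poles} its points around which the holonomy of $\cI$ is $-1$. The other points are removable, both for $\cI$ and for its bounded eigensections. The number of poles is even, and it is not zero because $\cI$ is nontrivial.

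Let $\phi$ be a nonzero eigensection. Near a pole $p$, let $z$ be the orthogonal projection onto $p^\perp\simeq\mathbb C$. Separation of variables gives
\[
\phi=\re(cz^{j/2})+O(|z|^{j/2+1}),\qquad c\neq0,\quad j\ge1\text{ odd},
\]
and the expansion can be differentiated. The nodal set of $\phi$ is a finite graph, as one sees on the branched double cover. It has degree $j$ at $p$, and even degree at each vertex which is not a pole. By Euler's formula, the number of nodal domains of $\phi$ is at least
\begin{equation}\label{euler}
2+\frac12\sum_{\text{poles}}(j-2).
\end{equation}
On each nodal domain, $|\phi|$ is a first Dirichlet eigenfunction.

The section $U$ itself is an eigensection with eigenvalue $d(d+1)$. As $\nabla U$ is bounded, it has $j\ge3$ at every pole.

Suppose that there are only two poles, $p$ and $q$. Near $p$ we have $U=O(|z|^{3/2})$ and $\nabla U=O(|z|^{1/2})$. The identity $x\cdot\nabla U=d\,U$ then gives $\pa_pU=O(|z|^{3/2})$. Since $n=3$, the eigensection $\pa_pU$ is not zero. It has $j\ge3$ at $p$ and $j\ge1$ at $q$, so by \eqref{euler} it has at least two nodal domains. One of them has area at most $2\pi$. Hence the eigenvalue $d(d-1)$ of $\pa_pU$ is at least $2$, in contradiction with $d<2$.

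Thus there are at least four poles, and by \eqref{euler} the section $U$ has at least four nodal domains. One of them has area at most $\pi$. By Lemma \ref{lem:cap}, $d(d+1)>\frac74\cdot\frac{11}4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cones}($iii$)]
Let $d\le\sqrt3$. Since $\sqrt3<7/4$, Proposition \ref{prop:three} and \eqref{sqrt3} give $n\le2$. Regarded as a planar cone, $\mf v$ has no singular point other than the origin, by Proposition \ref{prop:TT}($i$). So $U$ solves $U''+d^2U=0$ on $\Sp^1$, and it is periodic or antiperiodic. Therefore $2d$ is an integer, and after a rotation $|\mf v|=c\,|\re(x_1+ix_2)^d|$. The only possible degrees are $1$ and $3/2$.
\end{proof}

\subsection{Solutions of system \eqref{system}}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:liouville}]
A solution with finite growth rate has algebraic growth, because its components are subharmonic. By Theorem \ref{thm:ST}, its blow-down limits exist and are cones of degree $d$. Theorem \ref{thm:main} then follows from Theorem \ref{thm:cones}($i$).

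Under the assumption of Theorem \ref{thm:liouville} we have $d\le\sqrt3$. So $d\in\{1,3/2\}$ by Theorem \ref{thm:cones}($iii$), and Theorem \ref{thm:ST} gives the value of $k$.
\end{proof}

\section{Symmetry results}\label{sec:symmetry}

Without homogeneity we use Gaussian averages in place of spherical ones. Let $\gamma$ be the standard Gaussian measure on $\R^N$. Theorem \ref{thm:spectral}($i$) has the following counterpart.

\begin{lemma}\label{lem:gauss}
Let $\cI$ be a flat real line bundle with holonomy in $\{\pm1\}$ over an open set $\Omega\subset\R^N$. Let $V$ be a $j$-dimensional subspace of the closure of $C_c^\infty(\Omega;\cI)$ in $H^1(\gamma)$. Then
\[
\max_{\phi\in V\setminus\{0\}}\frac{\int|\nabla\phi|^2\,d\gamma}{\int\phi^2\,d\gamma}\ge1-\frac2j .
\]
\end{lemma}

\begin{proof}
By approximation we may assume $V\subset C_c^\infty(\Omega;\cI)$. For $M>N$ large, let
\[
\pi_M:\Sp^{M-1}\to\R^N,\qquad\pi_M(x)=\sqrt M\,(x_1,\dots,x_N).
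\]
The sections $\phi\circ\pi_M$, with $\phi\in V$, form a $j$-dimensional space of compactly supported sections of $\pi_M^*\cI$ over $\pi_M^{-1}(\Omega)$. They satisfy $|\nabla(\phi\circ\pi_M)|^2\le M\,|\nabla\phi|^2\circ\pi_M$. By Theorem \ref{thm:spectral}($i$) and the min-max principle, the stated inequality holds with $\gamma$ replaced by the image under $\pi_M$ of the uniform measure. These measures converge weakly to $\gamma$ as $M\to\infty$, and $V$ is finite-dimensional, so the inequality passes to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entire}]
Let $\phi_1,\dots,\phi_n$ be a basis of the space \eqref{dimension}, and put $F_{ij}=\phi_i\phi_j$ and $\Gamma_{ij}=\nabla\phi_i\cdot\nabla\phi_j$. By Lemma \ref{lem:derivatives}, we can test the equation $\Delta\phi_i=0$ with $\zeta\phi_j$ for every $\zeta\in C_c^\infty(\R^N)$. This gives
\begin{equation}\label{matrix}
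\Delta F=2\Gamma\qquad\text{in }\R^N,\text{ in the sense of distributions.}
\end{equation}
In particular each $\phi_i^2$ is subharmonic. The components of $\mf v$ are also subharmonic, so Caccioppoli's inequality gives $\int_{B_R}|\nabla U|^2\le CR^{N+2d-2}$ for $R\ge1$. By the mean value inequality,
\begin{equation}\label{growth}
|F(x)|\le C(1+|x|)^{2(d-1)} .
\end{equation}
By \eqref{caccioppoli}, $\int_{B_R}|\Gamma|$ grows at most polynomially in $R$.

For $t>0$ consider the positive definite matrix
\[
G(t):=\int F(\sqrt t\,x)\,d\gamma(x).
\]
The Gaussian kernel solves the heat equation, so \eqref{matrix} gives $G'(t)=\int\Gamma(\sqrt t\,x)\,d\gamma(x)$. Thus $G(t)$ and $tG'(t)$ are the matrices of the forms $\int\phi^2\,d\gamma$ and $\int|\nabla\phi|^2\,d\gamma$ in the basis $\phi_i(\sqrt t\,\cdot)$. By Lemma \ref{lem:derivatives} and the polynomial bounds, these rescaled sections are limits in $H^1(\gamma)$ of smooth sections with compact support.

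Let $\nu_1\le\dots\le\nu_n$ be the eigenvalues of $tG(t)^{-1}G'(t)$. They are nonnegative. Lemma \ref{lem:gauss}, applied to the span of the first $j$ eigenvectors, gives $\nu_j\ge1-2/j$. Consequently
\[
t\,\frac{d}{dt}\log\det G(t)=\sum_{j=1}^n\nu_j\ge\sum_{j=2}^n\Big(1-\frac2j\Big)\ge n-1-2\log n .
\]
On the other hand, \eqref{growth} implies $\det G(t)\le Ct^{n(d-1)}$ for $t\ge1$. Comparing the two estimates as $t\to+\infty$, we obtain $n-1-2\log n\le n(d-1)$, which completes the proof.
\end{proof}

\end{document}
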